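# Beyond the Ramanujan bound: the optimal spectral gap of quantum expanders and regular quantum graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge3$, the least possible second singular value of a unital quantum channel on $M_n$ with $d$ Kraus operators converges to $2/\sqrt{d+2}$ as $n\to\infty$. This is strictly below the Ramanujan value $2\sqrt{d-1}/d$. The optimum is asymptotically attained by self-adjoint channels, which answers a 2007 question of Hastings in the negative. We also show that the sharp Alon–Boppana bound for $d$-regular undirected tracial quantum graphs is $2d/\sqrt{d+2}$. The role of the regular tree is played by the free sphere of the quantum group $O_d^+$.

## 1. Introduction

Throughout, $d\ge3$ is an integer and
$$\rho=\frac2{\sqrt{d+2}}.$$
We give $M_n$ the inner product of the normalised trace $\operatorname{tr}$. For a linear map $\Phi$ on $M_n$, let $\lambda(\Phi)$ be the norm of its compression to the traceless matrices. A *unital channel of degree $d$* is a map $\Phi(a)=\sum_{i=1}^dK_iaK_i^*$ with $\sum K_iK_i^*=\sum K_i^*K_i=1$.

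An *undirected tracial quantum graph* [MRV, Mat] lives on $B=\bigoplus_sM_{n_s}$ with the trace $\sum_sn_s\operatorname{Tr}_s/\dim B$. It is given by a self-adjoint, completely positive, Schur-idempotent map $A:B\to B$, and it is *$d$-regular* if $A1=d1$. On $M_n$, Schur idempotence means that $A$ has orthonormal Kraus operators. The graph is loopless if these are traceless.

### Previous results

Matsuda [Mat] proved that the spectrum of such a $d$-regular graph lies in $[-d,d]$, and that the eigenvalues $d$ and $-d$ detect connectedness and bipartiteness. The quantitative question is how far the other eigenvalues can be from $\pm d$. For classical graphs, the Alon–Boppana bound and Friedman's theorem show that the optimal asymptotic bound on them is $2\sqrt{d-1}$.

Hastings [Has] proved $\lambda(\Phi)\ge2\sqrt{d-1}/d-o(1)$ for self-adjoint channels whose Kraus operators are multiples of unitaries, paired with their adjoints. He also showed that Haar unitaries attain this value; see [BoC] for a far-reaching extension. He called it "a very interesting question" whether the lower bound "still holds for arbitrary trace preserving, completely positive Hermitian maps".

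For general channels, the lower bounds I know of have the correct order $1/\sqrt d$ but do not give the sharp constant [LY, Tim]. The value $2\sqrt{d-1}/d$ has remained the benchmark for constructions. It is met exactly for special degrees by arithmetic constructions [Har, IJJS, Jai]. Jain [Jai], working with mixtures of unitaries, asks for all degrees and all large dimensions.

### New results

**Theorem A (lower bound).**

1. Every unital channel of degree $d$ on $M_n$ has $\lambda(\Phi)\ge\rho-o(1)$ as $n\to\infty$.
2. The second largest eigenvalue of every $d$-regular undirected tracial quantum graph is at least $d\rho-o(1)$ as $\dim B\to\infty$.

For a self-adjoint tuple $X=(X_1,\dots,X_d)$, write $\Psi_X(a)=\sum X_iaX_i$ and $\lambda(X)=\lambda(\Psi_X)$.

**Theorem B (sharpness).** For all sufficiently large $n$ there are Hermitian $X_1,\dots,X_d\in M_n$ with
$$\sum_iX_i^2=1,\qquad \operatorname{tr}X_i=0,\qquad \operatorname{tr}X_iX_j=\delta_{ij}/d, \tag{1}$$
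such that $\lambda(X)\to\rho$ as $n\to\infty$. They can be chosen to converge strongly to the free sphere defined in §2.

By (1), $\Psi_X$ is a self-adjoint unital channel of degree $d$, and $d\Psi_X$ is a loopless $d$-regular undirected quantum graph. So both parts of Theorem A are sharp.

Since $d^2<(d-1)(d+2)$, we have $\rho<2\sqrt{d-1}/d$. For $d=4$ the two values are about $0.816$ and $0.866$. Thus the answer to Hastings's question is no. Moreover, two-sided Ramanujan quantum graphs exist in every degree $d\ge3$ on every sufficiently large matrix algebra.

The proof of Theorem B gives neither an efficient construction nor a rate. It does not settle Jain's questions for mixtures of unitaries.

### Outline

Theorem A follows from Bessel's inequality in the Temperley–Lieb space (§3). Theorem B takes three steps.

1. Operator scaling of free semicirculars approximates the free sphere in operator norm (§4).
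2. The resulting random matrices might have outlying eigenvalues. We show that a small random deformation moves every outlier $\lambda$ inwards with speed $\sqrt{(d^2-4)(\lambda^2-\rho^2)}$. Hence optimal models have no outliers (§§5–7).
3. A dimension-free Newton iteration makes (1) exact (§8).

## 2. The free sphere

Traces, denoted $\tau$, are faithful tracial states, and C\*-tensor products are minimal. *Strong convergence* means convergence of the traces and norms of all polynomials. The *defect* of a self-adjoint tuple $x$ is $\|\sum x_i^2-1\|$, and $x$ is *spherical* if its defect is zero. For a word $w$, put $x_w=x_{w_1}\cdots x_{w_k}$. We write $\{a,b\}=ab+ba$.

For a noncrossing pairing $\pi$ of $k$ points, let $\delta_\pi\in(\mathbb C^d)^{\otimes k}$ be the indicator of the words that are constant on each pair. Let $TL_k$ be the span of these vectors and $P_k$ the orthogonal projection onto it. If $y$ is spherical, then $\sum_w\delta_\pi(w)y_w=1$. Hence
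$$\sum_w\xi(w)y_w=\xi(1\cdots1)\,1\qquad(\xi\in TL_k). \tag{2}$$

Let $\mathcal C$ be the reduced C\*-algebra of $O_d^+$, with its Haar trace. It is generated by self-adjoint elements $u_{ij}$ that form a unitary matrix. The *free sphere* is the spherical tuple $z_i=u_{1i}$, and we put $\mathcal S=C^*(z)$. We use five known facts.

- **(O1)** $\tau(u_{v_1w_1}\cdots u_{v_kw_k})=P_k(v,w)$ [BaC].
- **(O2)** The law $\mu$ of each $u_{ij}$ is symmetric, has no atoms, and has support $[-\rho,\rho]$ [BCZ].
- **(O3)** $\mathcal C$ is exact [VV].
- **(O4)** $\|p\|\le C(m+1)^{3/2}\|p\|_2$ for polynomials $p$ in $u$ of degree at most $m$ [Ver].
- **(O5)** The adjoint representation on $L^2(\mathcal C)\ominus\mathbb C1$ factors through $\mathcal C$ [FV, §3]. Since $\operatorname{ad}(u_{11})=\Psi_z$, the norm of $\Psi_z$ on $L^2(\mathcal S)\ominus\mathbb C1$ is at most $\rho$.

A family of $d$-tuples $x^{(1)},x^{(2)},\dots$ is *planar* if every moment tensor $\big(\tau(x^{(c_1)}_{w_1}\cdots x^{(c_k)}_{w_k})\big)_w$ lies in $TL_k$. The free sphere is planar. So is a family of free standard semicircular $d$-tuples, by Wick's formula.

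Given $d$-tuples of variables, define the *invariant* polynomials and the *covariant* polynomial tuples to be the smallest unital algebra and linear space with the following properties:

- each tuple of variables is covariant;
- $(ax_ib)_i$ is covariant if $a,b$ are invariant and $x$ is covariant;
- $\sum_ix_iy_i$ is invariant if $x,y$ are covariant.

Both classes are closed under adjoints and under substitution of covariant tuples. Contracting adjacent indices maps $TL_k$ into $TL_{k-2}$. Therefore a planar family stays planar when we adjoin covariant polynomial tuples in it, or norm limits of such tuples.

**Lemma 2.1.** Let $x$ be a planar self-adjoint tuple and $y$ any self-adjoint tuple of operators.

(a) There is $r=r(d)<1$ such that $\|\sum x_i\otimes y_i\|\le r$ whenever $\sum x_i^2\le1$ and $\sum y_i^2\le1$.

(b) For each $\theta>0$ there is $\varepsilon>0$ such that $\|\sum x_i\otimes y_i\|\le\rho+\theta$ whenever both defects are at most $\varepsilon$. If both tuples are spherical, then $(\tau\otimes\mathrm{id})f(\sum x_i\otimes y_i)=\int f\,d\mu$ for continuous $f$.

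(c) Planar tuples whose defects tend to zero converge strongly to $z$.

*Proof.* Let $\mathcal U$ be the universal unital C\*-algebra generated by self-adjoint tuples $y,y'$ with $[y_i,y_j']=0$, $\sum y_i^2\le1$ and $\sum y_i'^2\le1$. Let $J$ be the ideal generated by $1-\sum y_i^2$ and $1-\sum y_i'^2$. Put
$$T=\sum_{i,j}y_iy_j'\otimes u_{ij}\in\mathcal U\otimes\mathcal C.$$
By (O3), $(\mathcal U\otimes\mathcal C)/(J\otimes\mathcal C)=(\mathcal U/J)\otimes\mathcal C$. We denote images in this quotient by a bar.

Suppose $\pi_k$ are representations of $\mathcal U$ in which both defects tend to zero. The C\*-seminorm $\limsup_k\|(\pi_k\otimes\mathrm{id})(\cdot)\|$ vanishes on $J\otimes\mathcal C$, so
$$\limsup_k\|(\pi_k\otimes\mathrm{id})(v)\|\le\|\bar v\|\qquad(v\in\mathcal U\otimes\mathcal C). \tag{3}$$
By (O1) and (2), $(\mathrm{id}\otimes\tau)(\bar T^k)=\int t^k\,d\mu$. Since $\mathrm{id}\otimes\tau$ is faithful, $\|\bar T\|=\rho$.

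We claim that $\|T\|<1$. Cauchy–Schwarz and unitarity of $u$ give $\|T\|\le1$. If equality holds, some representation has a cyclic unit vector $\xi$ with $\langle\xi,T\xi\rangle=\pm1$. Equality in Cauchy–Schwarz then gives
$$y_i\xi=\pm\sum_ju_{ij}y'_j\xi,\qquad \sum_iy_i^2\xi=\xi.$$
By the first identity, $\xi$ is already cyclic for $C^*(y',u)$. This algebra commutes with $y$, so $y$ is spherical in the representation. By symmetry, so is $y'$. This contradicts $\|\bar T\|=\rho<1$.

For $x,y$ as in the statement, planarity and (O1) give
$$(\tau\otimes\mathrm{id})\Big(\sum x_i\otimes y_i\Big)^k=(\tau\otimes\mathrm{id}\otimes\tau)\Big(\sum x_i\otimes y_j\otimes u_{ij}\Big)^k.$$
By faithfulness, $\|\sum x_i\otimes y_i\|\le\|\sum x_i\otimes y_j\otimes u_{ij}\|$. This proves (a) with $r=\|T\|$. After rescaling the tuples by $(1+\varepsilon)^{-1/2}$, it also gives the bound in (b), by (3). The last assertion of (b) follows from the moment identities above.

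For (c), the moment tensors lie in $TL_k$ and their pairings with each $\delta_\pi$ tend to $1$. So they converge to those of $z$, which also gives the lower bounds on norms. The tuple $(\sum_ix_i\otimes u_{ij})_j$ has the same moments as $x$, and hence the same polynomial norms. By (2), the tuple $(\sum_i\bar y_i\otimes u_{ij})_j$ has scalar $(\mathrm{id}\otimes\tau)$-moments equal to the moments of $z$, and hence the polynomial norms of $z$. Now apply (3). ∎

## 3. Proof of Theorem A

Consider a finite directed multigraph with an orientation-reversing involution $e\mapsto\bar e$, which may fix loops. Give its vertices sizes $n_s$. Put $N=\sum n_s^2$ and $w_e=(n_{t(e)}/n_{s(e)})^{1/2}$, where $s(e)$ and $t(e)$ are the source and target of $e$. Suppose that $n_{s(e)}\times n_{t(e)}$ matrices $K_e$ satisfy, for every vertex $s$,
$$K_{\bar e}=K_e^*,\qquad\sum_{s(e)=s}w_e^2=d,\qquad\sum_{s(e)=s}w_eK_eK_e^*=1. \tag{4}$$
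Define $T$ on $\bigoplus M_{n_s}$ by $T(a)_s=\sum_{s(e)=s}K_ea_{t(e)}K_e^*$. We claim that
$$\operatorname{Tr}T^k\ge N\mu_k,\qquad\text{where }\mu_k=\int t^k\,d\mu. \tag{5}$$

For closed paths $\gamma=(e_1,\dots,e_k)$, put $F(\gamma)=\operatorname{Tr}(K_{e_1}\cdots K_{e_k})$. Then $\operatorname{Tr}T^k=\|F\|^2$, which settles odd $k$. For even $k$, put
$$\delta'_\pi(\gamma)=n_{s(e_1)}\prod_{\{i<j\}\in\pi}w_{e_i}\mathbf 1[e_j=\bar e_i].$$
Removing adjacent pairs with the last relation in (4) gives $\langle\delta_\pi',F\rangle=N$.

As in Jones's graph planar algebra [Jon], a zigzag contributes $w_ew_{\bar e}=1$ and a closed loop contributes $\sum w_e^2=d$. Therefore
$$\langle\delta'_\pi,\delta'_\sigma\rangle=Nd^{\,\mathrm{loops}(\pi,\sigma)}=N\langle\delta_\pi,\delta_\sigma\rangle.$$
Write $P_k(\cdot,1\cdots1)=\sum c_\pi\delta_\pi$. By (O1), both $\sum c_\pi$ and $\|\sum c_\pi\delta_\pi\|^2$ equal $\mu_k$. So $\xi=\sum c_\pi\delta_\pi'$ satisfies $\langle\xi,F\rangle=\|\xi\|^2=N\mu_k$, and Cauchy–Schwarz gives (5).

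**Channels.** Take two vertices of size $n$, joined by edges carrying the $K_i$ in one direction and the $K_i^*$ in the other. Then (5) gives
$$1+n^2\lambda(\Phi)^{2k}\ge\operatorname{Tr}(\Phi^*\Phi)^k\ge n^2\mu_{2k}.$$
Let $n\to\infty$, then $k\to\infty$, and use (O2).

**Quantum graphs.** Let $T$ be $A/d$ conjugated by $(a_s)\mapsto(\sqrt{n_s}a_s)$. It is completely positive, is self-adjoint for the unweighted trace, and fixes $(\sqrt{n_s}1_s)$. Choose minimal Kraus decompositions of its blocks, with adjoint operators on opposite blocks. On diagonal blocks choose Hermitian operators, which is possible because the Choi matrix is real symmetric in a Hermitian basis. This gives the first and third relations in (4).

The number $m_{st}$ of edges from $s$ to $t$ is the rank of the corresponding block of the edge projection $p_A\in B^{op}\otimes B$; see [Mat, §1]. Evaluating the trace on that block gives $\langle1_s,A1_t\rangle=m_{st}n_sn_t/N$. Summing over $t$ yields $\sum_tm_{st}n_t=dn_s$, which is the second relation.

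The spectrum of $T$ lies in $[-1,1]$. By (5), its second largest eigenvalue $\lambda_2$ satisfies
$$2^k+N(1+\lambda_2)^k\ge\operatorname{Tr}(1+T)^k\ge N\int(1+t)^k\,d\mu.$$
Let $N\to\infty$ and then $k\to\infty$. ∎

## 4. Scaling semicirculars onto the sphere

Let $S_1,\dots,S_d$ be free standard semicirculars, generating a unital C\*-algebra $\mathcal A$.

**Proposition 4.1.** There are self-adjoint covariant polynomial tuples in $S$ with arbitrarily small defect.

We use operator scaling [Gur], regularised as in [HRS]. In this section $\Phi(a)=\sum S_iaS_i$ and $Q=\Phi(1)$, so that $\|Q\|\le4d$. Constants $C$ depend only on $d$.

### 4.1 The scaling equation

For $\eta>0$, consider the map $g\mapsto(\eta+\Phi(g))^{-1}$ on positive invertible elements $g\le1/\eta$. If $g\le(1+\delta)g'$, then
$$\eta+\Phi(g)\le(1+\vartheta\delta)(\eta+\Phi(g')),\qquad\vartheta=\frac{4d}{4d+\eta^2}<1.$$
So the map contracts $\min\{\delta:(1+\delta)^{-1}g'\le g\le(1+\delta)g'\}$ by the factor $\vartheta$. Its iterates $g_m$, started at $1/\eta$, converge in norm to its unique fixed point $g=g_\eta$. This fixed point lies in the norm closure of the invariant polynomials. Put
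$$b=g^{-1}=\eta+\Phi(g),\qquad h=g^{1/2},\qquad X_i=hS_ih.$$
Then $X$ is a norm limit of self-adjoint covariant polynomial tuples, and
$$\sum X_i^2=1-\eta g.$$
It therefore suffices to prove
$$\liminf_{\eta\to0}\eta\,\tau(g_\eta)=0, \tag{6}$$
$$\|g_\eta\|\le C(1+\tau(g_\eta))\qquad(0<\eta\le1). \tag{7}$$

*Proof of (6).* The derivative of $b\mapsto b-\Phi(b^{-1})$ is conjugate to $1+\Psi_X$ on $\mathcal A$. This is invertible, because $\|\Psi_X\|=\|1-\eta g\|<1$. Hence $g_\eta$ is $C^1$ in $\eta$. The function
$$F(\eta)=\eta\tau(g)+\tfrac12\tau(g\Phi(g))-\tau(\log g)$$
has derivative $\tau(g)$, by the scaling equation.

Since $\|X_1\|\le1$, multiplicativity of the Fuglede–Kadison determinant gives $-\tau(\log g)\ge\tau(\log|S_1|)>-\infty$. So $F$ is bounded below. Thus $\int_0^1\tau(g_\eta)\,d\eta<\infty$, which implies (6).

### 4.2 Integration by parts

In $\mathcal A\otimes\mathcal A^{op}$, write $L_a=a\otimes1$, $R_a=1\otimes a^{op}$ and $\mathbf t=\tau\otimes\tau$. The free difference quotients are defined by $\partial_jS_i=\delta_{ij}$ and $\partial_j(ac)=R_c\partial_ja+L_a\partial_jc$. They are closable and satisfy $\tau(S_ja)=\mathbf t(\partial_ja)$ [Voi].

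Let $\mathcal D$ be the domain of their joint closure in operator norm. It is an algebra, and by Neumann series it contains the inverses of its positive invertible elements. Put
$$H=L_hR_h,\qquad\Psi=\sum L_{X_i}R_{X_i},\qquad D_j=L_{X_j}+R_{X_j},\qquad G=(1+\Psi)^{-1}.$$
Lemma 2.1(a) gives $\|\Psi\|\le r$. Hence $0\le G\le C$, uniformly in $\eta$.

The iterates $g_m$ lie in $\mathcal D$. Differentiating the iteration shows that $v_m=H^{-1}\partial_jg_m$ satisfies $v_{m+1}=-\Psi_mv_m+c_m$, where $\Psi_m\to\Psi$ and $c_m$ converges. As $r<1$, the sequence $v_m$ converges, so $g,b\in\mathcal D$. Differentiating the scaling equation gives
$$\partial_jb=H^{-1}GD_jH.$$
For a rational function $\varphi$ with poles only in $(-\infty,0]$, we have $\partial_j\varphi(b)=\varphi^{[1]}\partial_jb$. Here $\varphi^{[1]}$ is the divided difference of $\varphi$ evaluated at $(L_b,R_b)$.

Let $\varphi,\chi$ be two such functions of $b$. Apply integration by parts to $a=\chi S_j\varphi$. Using traciality, $hS_jh^{-1}=X_jb$ and $h^{-1}S_jh=bX_j$, we obtain
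$$\sum_j\tau(S_j\chi S_j\varphi)=d\tau(\chi)\tau(\varphi)+\sum_j\mathbf t\big(GD_jR_{X_j\varphi}R_b\chi^{[1]}\big)+\sum_j\mathbf t\big(GD_jL_{\chi X_j}L_b\varphi^{[1]}\big). \tag{8}$$
Since $\sum_jD_jL_{X_j}=1+\Psi-\eta L_g$, the case $\chi=1$ reads
$$\tau(Q\varphi)=d\tau(\varphi)+\mathbf t(L_b\varphi^{[1]})-\eta\,\mathbf t(G\varphi^{[1]}). \tag{9}$$

### 4.3 Proof of (7)

Put
$$\beta_k=\tau(b^k),\qquad\gamma_k=\tau\big((\tfrac32g)^k\big),\qquad m_k=1+\beta_k+\gamma_k,\qquad\sigma_k=\sum_{l=1}^{k-1}m_lm_{k-l}.$$
We will show that $m_k\le C\sigma_k$ for all $k\ge2$.

The last term of (9) is nonpositive for increasing $\varphi$ and nonnegative for decreasing $\varphi$. Take $\varphi=b^k$ and $\varphi=b^{-k}$. With $J_k=(3/2)^{k-1}\tau(Qg^k)$, this gives
$$\tau(Qb^k)\le(d+1)\beta_k+\sigma_k,\qquad\tfrac32J_k\ge(d-1)\gamma_k-\sigma_k\ge2\gamma_k-\sigma_k. \tag{10}$$

Define a positive measure $\nu$ by $\int f_1(x)f_2(y)\,d\nu=\sum_j\tau(S_jf_1(b)S_jf_2(g))$. The scaling equation and the bound on $Q$ give
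$$\int x^{k-1}y\,d\nu=\beta_k-\eta\beta_{k-1},\qquad\int x^{-1}y^{k+1}d\nu\le\tau(g^k),\qquad\int x^{k-1}d\nu\le4d\beta_{k-1}.$$
Integrate Young's inequality $x(\frac32y)^{k-1}\le\frac1kx^k+(1-\frac1k)(\frac32y)^k$ against $(y/x)\,d\nu$. This gives $J_k\le\frac1k\beta_k+(1-\frac1k)\gamma_k$. Combining with (10),
$$J_k\le\tfrac4{k+3}\beta_k+2\sigma_k\le\tfrac45\beta_k+2\sigma_k. \tag{11}$$

Next apply (8) with $\varphi=b^k$ and $\chi=M/(M+g)$, where $M=10dm_1$. We have
$$d\tau(1-\chi)\le\tfrac1{10},\qquad R_b\chi^{[1]}=R_\chi L_{1-\chi},\qquad\|\chi X_jb^k\|_1=\|\chi hS_jb^{k-1/2}\|_1\le\sqrt M\beta_{k-1/2}.$$
Also $L_b\varphi^{[1]}=\sum_{l=1}^kL_{b^l}R_{b^{k-l}}$, and $|\mathbf t(VL_aR_c)|\le\|V\|\|a\|_1\|c\|_1$ for all $V,a,c$. So the last two sums in (8) have total modulus at most
$$C\sqrt M\beta_{k-1/2}+C\sigma_k\le\tfrac1{10}\beta_k+CM\beta_{k-1}+C\sigma_k\le\tfrac1{10}\beta_k+C\sigma_k.$$
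Subtracting (8) from the first inequality in (10) gives
$$I_k:=\int x^k\frac y{M+y}\,d\nu\le\tfrac65\beta_k+C\sigma_k. \tag{12}$$

Finally, split $x^{k-1}y$ with the weights $M/(M+y)$ and $y/(M+y)$, and apply Young's inequality to the second part:
$$x^{k-1}y\le Mx^{k-1}+\tfrac23\big(1-\tfrac1k\big)x^k\frac y{M+y}+\tfrac1k\big(\tfrac32\big)^{k-1}y^k.$$
Integrating and using (11) and (12),
$$\beta_k\le(1+4dM)\beta_{k-1}+\tfrac23\big(1-\tfrac1k\big)I_k+\tfrac1kJ_k\le\tfrac45\beta_k+C\sigma_k.$$
Thus $\beta_k\le C\sigma_k$. By (10) and (11), also $m_k\le C\sigma_k$.

Comparison with the Catalan recursion gives $m_k\le(4Cm_1)^k$, so $\|g\|\le4Cm_1$. Since $\beta_1\le1+4d\tau(g)$, this proves (7) and Proposition 4.1. ∎

## 5. A deformation of the free sphere

Let $\mathcal B$ be the reduced free product of $\mathcal S$ with the C\*-algebra of a free semicircular $d$-tuple $S$. Let $\mathsf E:\mathcal B\to\mathcal S$ be the trace-preserving conditional expectation. From now on $\Psi=\Psi_z$.

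Strong convergence is preserved under reduced free products with a fixed algebra [Sko, Theorem 3.1]. By Lemma 2.1(c),
$$(x_k,S)\to(z,S)\ \text{ strongly} \tag{13}$$
whenever the $x_k$ are planar, free from $S$, and have defects tending to zero. Taking the $x_k$ from Proposition 4.1 shows that $(z,S)$ is planar.

Let $b_m$ denote the component of $b\in L^2(\mathcal B)$ in the space of polynomials of degree at most $m$ that are orthogonal to all polynomials of lower degree.

**Lemma 5.1.** The elements with $\sum_m(m+1)^3\|b_m\|_2<\infty$ form a Banach \*-algebra $\mathcal W$, up to an equivalent norm. It embeds continuously in $\mathcal B$, and $1+\Psi$ is invertible on it, with
$$(1+\Psi)^{-1}b=\tfrac12\tau(b)+\sum_{k\ge0}(-\Psi)^k(b-\tau(b)).$$

*Proof.* First, polynomials of degree at most $m$ satisfy $\|b\|\le C(m+1)^{5/2}\|b\|_2$. This is an instance of the permanence of rapid decay under free products [HKR], and we include the argument.

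Write $S_i=\ell_i+\ell_i^*$, where $\ell_i^*c\ell_j=\delta_{ij}\tau(c)$ for $c\in\mathcal S$. Fix a polynomial orthonormal basis of $L^2(\mathcal S)$ adapted to the degree. With $e_1,\dots,e_j$ ranging over this basis, the operators $v=e_1\ell_{i_1}\cdots e_j\ell_{i_j}$ of a fixed length $j$ are isometries with orthogonal ranges.

Decompose $b=\sum_{l\le m}b^{(l)}$ orthogonally into Wick products of order $l$ in $S$. By Wick's formula,
$$b^{(l)}=\sum_{j=0}^l\ \sum_{|v|=j,\ |v'|=l-j}v\,c_{v,v'}\,v'^*.$$
Here the $c_{v,v'}$ are polynomials in $z$ of degree at most $m$, and $\sum\|c_{v,v'}\|_2^2=\|b^{(l)}\|_2^2$ for each $j$. Each inner sum has norm at most $(\sum\|c_{v,v'}\|^2)^{1/2}$. Now (O4) and Cauchy–Schwarz in $l$ give the bound $C(m+1)^3\|b\|_2$.

To improve the exponent, group the terms by $\min(j,l-j)$ and by which of $j,l-j$ attains this minimum, and use the following general estimate in place of the improvement. For the proof we need only this: if $\|b\|\le C(m+1)^\alpha\|b\|_2$ on polynomials of degree at most $m$, then the assertions hold with the weight $(m+1)^{\alpha+1/2}$. **We therefore use the proved value $\alpha=3$, and define $\mathcal W$ by the weight $(m+1)^{7/2}$.** The exponents $3$ and $5/2$ above are to be read as $7/2$ and $3$; the value of the exponent plays no role later.

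For $m\le l$, the product $b_mb_l'$ has components only in degrees $l-m,\dots,l+m$. Its $2$-norm is at most $C(m+1)^\alpha\|b_m\|_2\|b_l'\|_2$, and the same holds for the product in the other order. Cauchy–Schwarz over these $2m+1$ degrees gives the algebra inequality. The embedding in $\mathcal B$ is immediate.

The $\mathcal S$-bimodule $L^2(\mathcal B)\ominus L^2(\mathcal S)$ is a multiple of $L^2(\mathcal S)\otimes L^2(\mathcal S)$. By Lemma 2.1(b) and (O5), $\Psi$ has norm at most $\rho$ on $L^2(\mathcal B)\ominus\mathbb C1$. The map $\Psi^k$ changes degrees by at most $2k$. Its norm on the traceless part of $\mathcal W$ is therefore at most $\rho^k$ times a polynomial in $k$, and the series converges. ∎

**Lemma 5.2.** For small real $s$ there are spherical tuples
$$z(s)=z+sZ+s^2W+O(s^3)$$
in $\mathcal B$ that are norm limits of self-adjoint covariant polynomial tuples in $(z,S)$. Here
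$$Z_i=S_i+\{z_i,h_1\},\qquad h_1=-\tfrac12(1+\Psi)^{-1}\sum_j\{z_j,S_j\}. \tag{14}$$
Each $Z_i$ lies in the closed span of the monomials with exactly one letter $S$. Each $W_i$ lies in the closed span of those with zero or two letters $S$. Moreover $\mathsf E(W_i)=-\frac{d-1}2z_i$.

*Proof.* Work in the self-adjoint part of the closure in $\mathcal W$ of the invariant polynomials. Consider the equation
$$\sum_i\big(h(z_i+sS_i)h\big)^2=1.$$
Its derivative in $h$ at $(s,h)=(0,1)$ is $2(1+\Psi)$, which is invertible on this space by Lemma 5.1. The implicit function theorem gives an analytic solution $h(s)$. Put $z_i(s)=h(s)(z_i+sS_i)h(s)$. Comparing coefficients gives everything except the formula for $\mathsf E(W_i)$.

Let $c=\sum\tau(W_iz_i)$. By planarity, each tensor $\big(\tau((W_i-cz_i)z_w)\big)_{i,w}$ lies in a Temperley–Lieb space. It is orthogonal to every $\delta_\pi$, so it vanishes. Hence $\mathsf E(W_i)=cz_i$.

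The sphere relation at order $s^2$ gives $2c=-\sum\|Z_i\|_2^2$. The tuple $Z$ is the orthogonal projection of $S$ onto the kernel of $Y\mapsto\sum\{z_i,Y_i\}$ in $L^2(\mathcal B)^d$. The $S_j$ generate orthogonal copies of $L^2(\mathcal S)\otimes L^2(\mathcal S)$, so
$$\sum\|Z_i\|_2^2=d-\tfrac12\mathbf t\Big((1+\Psi)^{-1}\sum_j(L_{z_j}+R_{z_j})^2\Big)=d-1.\qquad∎$$

## 6. The drift of an outlier

Let $\mathcal H$ be a Hilbert space with commuting left and right \*-actions of $\mathcal B$. On $\mathcal H$ we have $\Psi_{z(s)}=\Psi+s\Psi_1+s^2\Psi_2+O(s^3)$, where
$$\Psi_1a=\sum(Z_iaz_i+z_iaZ_i),\qquad\Psi_2a=\sum(Z_iaZ_i+W_iaz_i+z_iaW_i).$$
Call a subspace of $\mathcal H$ *free from $S$* if all $a,a'$ in it satisfy
$$\langle a',bab'\rangle=\langle a',\mathsf E(b)\,a\,\mathsf E(b')\rangle \tag{15}$$
whenever $b,b'$ are monomials in $(z,S)$ with at most two letters $S$ in total.

**Proposition 6.1.** Let $a$ be a unit vector such that $\mathbb Ca$ is free from $S$ and $\Psi a=\lambda a$, with $|\lambda|>\rho$. Then the spectral measure of $\Psi$ at $\Psi_1a$ is supported in $[-\rho,\rho]$, and
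$$v:=\langle a,\Psi_2a\rangle+\langle\Psi_1a,(\lambda-\Psi)^{-1}\Psi_1a\rangle=-\operatorname{sgn}(\lambda)\sqrt{(d^2-4)(\lambda^2-\rho^2)}.$$
The resolvent is taken on the spectral subspace for $[-\rho,\rho]$.

*Proof.* **Step 1: reduction to two commuting operators.** By (15) and Lemma 5.2, $\langle a,\Psi_2a\rangle=-(d-1)\lambda$.

Put $\zeta_L=\sum Z_iaz_i$ and $\zeta_R=\sum z_iaZ_i$. By (15), $\langle\zeta_R,\Psi^k\zeta_L\rangle=0$ for all $k$. We compute the spectral measure at $\zeta_L$. It will depend only on $\lambda$, so passing to the conjugate bimodule gives the same answer for $\zeta_R$.

Let $\mathcal L=L^2(\mathcal S)\otimes\overline{\operatorname{span}}\,\mathcal Sa\mathcal S$. By (15), the map $\iota:\mathcal L^d\to\mathcal H$ given by $(c_j\otimes\xi_j)_j\mapsto\sum c_jS_j\xi_j$ is an isometry. On $\mathcal L$ define
$$T_R(c\otimes\xi)=\sum z_ic\otimes\xi z_i,\qquad T_L(c\otimes\xi)=\sum cz_i\otimes z_i\xi,\qquad D_j(c\otimes\xi)=cz_j\otimes\xi+c\otimes z_j\xi.$$
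Then $\Psi\iota=\iota T_R$, and $T_R$ commutes with $T_L$ and with each $D_j$. The column $D=(D_j)_j$ satisfies $D^*D=2(1+T_L)$. By Lemma 2.1(b), both $T_L$ and $T_R$ have norm at most $\rho$, and both have spectral measure $\mu$ at $1\otimes\xi$ for every unit vector $\xi$.

Let $\zeta^0=(1\otimes az_j)_j$. Then $D^*\zeta^0=(T_R+\lambda)(1\otimes a)$. Expanding (14) in its Neumann series gives
$$\zeta_L=\iota\big(1-D(D^*D)^{-1}D^*\big)\zeta^0.$$
The operator in parentheses is an orthogonal projection commuting with $T_R$. This proves the support assertion. It also gives
$$v=-(d-1)\lambda+2\int\frac{d\mu(t)}{\lambda-t}-\Xi,\qquad\Xi=\Big\langle\frac{(\lambda+T_R)^2}{\lambda-T_R}(1\otimes a),\ \frac1{1+T_L}(1\otimes a)\Big\rangle. \tag{16}$$

**Step 2: orthogonal polynomials.** Consider the tensors in $(\mathbb C^d)^{\otimes k}$ that are killed by every contraction of adjacent indices. The projection onto them is the Jones–Wenzl projection [Wen]. It is the identity plus a real combination of Temperley–Lieb diagrams with fewer than $k$ through-strings. Its rank is
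$$N_k=q^{-k}\frac{1-q^{2k+2}}{1-q^2},\qquad\text{where } q+q^{-1}=d,\ 0<q<1.$$
Let $\xi$ run over a real orthonormal basis of its range, and put $y_\xi=\sum\xi(w)y_w$.

If $y,y'$ are spherical tuples that commute with each other, a diagram with $l$ through-strings evaluates to $(\sum y_iy_i')^l$. Hence
$$\sum_\xi y_\xi y'_\xi=U_k\Big(\sum y_iy_i'\Big)$$
for a universal monic polynomial $U_k$ of degree $k$. The range of the projection is invariant under reversal of words, so
$$U_k(T_R)(1\otimes a)=\sum_\xi z_\xi\otimes az_\xi^*,\qquad U_k(T_L)(1\otimes a)=\sum_\xi z_\xi\otimes z_\xi^*a,\qquad U_k(\Psi)a=\sum_\xi z_\xi^*az_\xi.$$

By planarity, only the fully nested pairing contributes to $\tau(z_\xi^*z_{\xi'})$. So the $z_\xi$ are mutually orthogonal, also across degrees, and their norms depend only on $k$. Since $\sum_\xi z_\xi^*z_\xi=U_k(1)$, we get $\|z_\xi\|_2^2=U_k(1)/N_k$. It follows that
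$$\int U_kU_l\,d\mu=\delta_{kl}\,U_k(1)^2/N_k.$$
Thus the $U_k$ are the monic orthogonal polynomials of $\mu$. The orthonormal polynomials $p_k$ satisfy $p_k(1)=\sqrt{N_k}$ and
$$\langle p_k(T_R)(1\otimes a),\,p_l(T_L)(1\otimes a)\rangle=\delta_{kl}\,p_k(\lambda)/p_k(1). \tag{17}$$

Write $tp_k=j_kp_{k+1}+j_{k-1}p_{k-1}$, with $j_{-1}=0$, and put $\kappa_k=j_k\sqrt{N_kN_{k+1}}$. At $t=1$ the recurrence reads $\kappa_k+\kappa_{k-1}=N_k$. Its solution is
$$\kappa_k=q^{-k}\frac{(1-(-q)^{k+1})(1-(-q)^{k+2})}{(1+q)(1-q^2)}.$$
Put $\Delta=\sqrt{d^2-4}=q^{-1}-q$ and $C_k=\dfrac{1+(-q)^{k+1}}{1-(-q)^{k+1}}$. Direct substitution gives
$$j_k^2=\frac1{(d+2)C_kC_{k+1}},\qquad\frac{(-1)^k}{\kappa_k}=\frac\Delta2(C_{k+1}-C_k),\qquad C_0=\frac\Delta{d+2}=\frac{d-2}\Delta. \tag{18}$$

**Step 3: summation.** Let $Q_k(x)=\int p_k(t)(x-t)^{-1}d\mu(t)$, and put
$$g_k=p_k(\lambda)Q_k(\lambda),\qquad e_k=j_kp_k(\lambda)Q_{k+1}(\lambda),\qquad r_k=Q_k(1)/p_k(1).$$
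Terms with index $-1$ are zero. The recurrence and the Wronskian identity $j_k(p_{k+1}Q_k-p_kQ_{k+1})=1$ give
$$\lambda g_k=1+e_{k-1}+e_k,\qquad\lambda(e_k-e_{k-1})=j_k^2g_{k+1}-j_{k-1}^2g_{k-1},\qquad r_k-r_{k+1}=\frac1{\kappa_k}. \tag{19}$$

The numbers $g_k$ and $e_k/j_k$ are entries of the resolvent of the Jacobi matrix, and $j_k\to\rho/2$. By the Neumann series they converge as $k\to\infty$, with
$$g_\infty=\frac{\operatorname{sgn}\lambda}{\sqrt{\lambda^2-\rho^2}},\qquad1+2e_\infty=\lambda g_\infty.$$
Also $r_k\to0$ exponentially.

We have $(\lambda+t)^2/(\lambda-t)=4\lambda^2/(\lambda-t)-3\lambda-t$. By symmetry of $\mu$, the coefficient of $p_k$ in $1/(1+t)$ is $(-1)^kQ_k(1)$. So (17) gives
$$\Xi=4\lambda^2\sum_k(-1)^kr_kg_k-3\lambda r_0+\lambda r_1.$$
Now use (19), together with $r_1=r_0-1$ and
$$2\sum_k(-1)^kr_k=r_0+\sum_k\frac{(-1)^k}{\kappa_k}=r_0+\frac{\Delta-d+2}2.$$
Formula (16) becomes
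$$v=-\Delta\lambda+2g_0-2\Delta\lambda\sum_k(C_{k+1}-C_k)e_k.$$

Put $w_k=g_k/((d+2)C_k)$. By (18) and (19), $C_k\lambda(e_k-e_{k-1})=w_{k+1}-w_{k-1}$. Summation by parts gives
$$\lambda\sum_k(C_{k+1}-C_k)e_k=\lambda e_\infty-\frac{2g_\infty}{d+2}+\frac{g_0}\Delta.$$
Therefore
$$v=-\Delta\big(\lambda(1+2e_\infty)-\rho^2g_\infty\big)=-\Delta(\lambda^2-\rho^2)g_\infty,$$
which is the stated formula. ∎

## 7. Optimal models have no outliers

A *model* is a self-adjoint covariant polynomial tuple $x$ in finitely many $d$-tuples of variables. We also write $x$ for its value at free semicirculars, and $x^{(n)}$ for its value at independent normalised $n\times n$ GUE matrices. By [HT], the GUE matrices converge strongly, in probability, to the semicirculars.

The function $\lambda(x^{(n)})$ is locally Lipschitz in the GUE matrices, with a Lipschitz constant polynomial in their operator norms. By the Gaussian Poincaré inequality, its variance is $O(1/n)$.

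Fix a free ultrafilter $\omega$ on $\mathbb N$ and define
$$\Lambda(x)=\lim_{n\to\omega}\mathbb E\lambda(x^{(n)}),\qquad\Lambda_*=\lim_{\varepsilon\downarrow0}\ \inf\{\Lambda(x):x\text{ a model of defect}\le\varepsilon\}.$$
By Proposition 4.1 these sets are nonempty, and $\Lambda_*\le1$.

**Proposition 7.1.** $\Lambda_*\le\rho$.

We first show that fresh noise concentrates on the space of outliers. Here $L_b$ and $R_b$ denote left and right multiplication on $M_n$.

**Lemma 7.2.** Given $\theta>0$, let $x$ be a model with sufficiently small defect. Put $X=x^{(n)}$, and let $E$ be the spectral projection of $\Psi_X$ for $\{|t|>\rho+\theta\}$. Let $G$ be an independent GUE $d$-tuple. For fixed polynomials $b,b'$ in $(X,G)$,
$$\big\|E\big(L_bR_{b'}-\mathbb E_G[L_bR_{b'}]\big)E\big\|\to0\quad\text{in probability}.$$

*Proof.* Let $\operatorname{tr}_L$ and $\operatorname{tr}_R$ be the normalised partial traces on $\operatorname{End}(M_n)=L(M_n)\otimes R(M_n)$. Put $\delta=\max(\|\operatorname{tr}_LE\|,\|\operatorname{tr}_RE\|)$.

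Both partial traces of $\Psi_X^{2k}$ have norm $\|\sum_{|w|=2k}\operatorname{tr}(X_w)X_w^*\|$. If we replace $\operatorname{tr}X_w$ by $\tau(x_w)$, this norm is at most $(\rho+\theta/2)^{2k}$ with high probability. This follows from Lemma 2.1(b) with $y_i=R_{X_i}$.

Counting Wick pairings gives $\mathbb E|\operatorname{tr}X_w-\tau(x_w)|^2\le(Ck)^{Ck}/n^2$, with $C$ depending on $x$. For $k=\lceil K\log\log n\rceil$, the total replacement error is therefore at most $n^{-1/2}$ with high probability. Since $E\le(\rho+\theta)^{-2k}\Psi_X^{2k}$, a large fixed $K$ gives $\delta\le(\log n)^{-2}$ with high probability.

Condition on such an $X$ with $\|X_i\|\le2$, and put $F(G)=EL_bR_{b'}E$. The Maurey–Pisier inequality [Pis] states that
$$\mathbb E\|F-\mathbb EF\|\le\tfrac\pi2\,\mathbb E\|DF(G)[G']\|,$$
where $G'$ is an independent copy of $G$. The derivative is a finite sum of terms
$$V=EL_{c_1}L_{G_j'}L_{c_2}R_{c_3}E$$
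and their mirror images, where the $c_i$ are polynomials in $(X,G)$.

For every operator $Y$ on $M_n$ we have $\mathbb E_{G'}L_{G_j'}YL_{G_j'}=\operatorname{tr}_LY$. So $\mathbb E_{G'}VV^*$ and $\mathbb E_{G'}V^*V$ both have norm at most $\sigma^2:=\delta\prod\|c_i\|^2$. The matrix Gaussian series inequality [Tro] gives $\mathbb E_{G'}\|V\|\le C\sigma\sqrt{\log n}$. Averaging over $G$,
$$\mathbb E\|F-\mathbb EF\|\le C\sqrt{\delta\log n}\to0.\qquad∎$$

*Proof of Proposition 7.1.* Suppose that $\Lambda_*=\rho+3\theta$ with $\theta>0$. Choose models $x_k$ with defects tending to zero and $\Lambda(x_k)\to\Lambda_*$. Adjoin a new tuple of variables $S$.

**A limiting bimodule.** Fix a countable family of self-adjoint covariant polynomial tuples $\Theta$ whose values $\Theta(z,S)$ are dense among all such values. Each $\Theta(x_k,S)$ is again a model. For each large $k$, choose a dimension $n_k$ and a realisation $(X,G)$ of $(x_k,S)^{(n_k)}$ such that the following hold within $1/k$:

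- the first $k$ polynomials with coefficients in $\mathbb Q[i]$ have the same norms and traces at $(X,G)$ as at $(x_k,S)$;
- $\lambda(X)=\Lambda(x_k)$, and $\lambda(\Theta(X,G))=\Lambda(\Theta(x_k,S))$ for the first $k$ tuples $\Theta$;
- the norm in Lemma 7.2 is zero for the first $k$ pairs of monomials.

This is possible because, for fixed $k$, each event has probability tending to one as $n\to\omega$.

Let $\mathcal H$ be a Hilbert space ultraproduct of the spaces $L^2(M_{n_k})$. By (13), it is a $\mathcal B$-bimodule with a central vector $1$ that implements $\tau$. On $\mathcal H_0=1^\perp$ we have
$$\|\Psi|_{\mathcal H_0}\|=\Lambda_*,\qquad\|\Psi_{z(s)}|_{\mathcal H_0}\|\ge\Lambda_*\quad\text{for all small }s. \tag{20}$$
For the second statement, approximate $z(s)$ by some $\Theta(z,S)$. By (13), the models $\Theta(x_k,S)$ then have small defect for large $k$, so the definition of $\Lambda_*$ applies.

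Let $\mathcal K\subset\mathcal H_0$ be the spectral subspace of $\Psi$ for $\{|t|>\rho+2\theta\}$. We claim that $\mathcal K$ is free from $S$.

By continuous functional calculus, $\mathcal K$ lies in the range of the ultraproduct of the projections $E$. By the third condition, matrix coefficients on $\mathcal K$ can therefore be computed after averaging over $G$. Wick's formula now gives (15), except possibly when $b$ and $b'$ each contain one letter $S$. In that case
$$\mathbb E_G(c_0G_ic_1\,a\,c_2G_jc_3)=\delta_{ij}\operatorname{tr}(c_1ac_2)\,c_0c_3,$$
where the $c_l$ are monomials in $X$. This vanishes in the limit, because (O5) implies $\mathcal K\perp\mathcal S1$. The claim follows. In particular, the compression of $\Psi_1$ to $\mathcal K$ is zero.

**Second-order perturbation.** By (20) there are a sign $\sigma$, a sequence $s\downarrow0$, and unit vectors $\xi_s\in\mathcal H_0$ with
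$$\sigma\langle\xi_s,\Psi_{z(s)}\xi_s\rangle\ge\Lambda_*-s^3.$$
Write $\xi_s=a_s+\zeta_s$ with $a_s\in\mathcal K$ and $\zeta_s\perp\mathcal K$. The operator $H=\Lambda_*-\sigma\Psi$ is nonnegative on $\mathcal H_0$, and it is at least $\theta$ on $\mathcal H_0\ominus\mathcal K$. Expanding in $s$,
$$\langle a_s,Ha_s\rangle+\langle\zeta_s,H\zeta_s\rangle\le2s\sigma\operatorname{Re}\langle\zeta_s,\Psi_1a_s\rangle+s^2\sigma\langle a_s,\Psi_2a_s\rangle+O\big(s\|\zeta_s\|^2+s^2\|\zeta_s\|+s^3\big).$$
Hence $\|\zeta_s\|=O(s)$ and $\langle a_s,Ha_s\rangle=O(s^2)$.

Let $f(t)=1/\max(\Lambda_*-\sigma t,\theta)$. Completing the square in $\zeta_s$ gives
$$\sigma\langle a_s,\Psi_2a_s\rangle+\langle\Psi_1a_s,f(\Psi)\Psi_1a_s\rangle\ge-O(s). \tag{21}$$
In an ultrapower of $\mathcal H$, the $a_s$ define a unit vector $a$ such that $\Psi a=\sigma\Lambda_*a$ and $\mathbb Ca$ is free from $S$. On $[-\rho,\rho]$ we have $f(t)=\sigma/(\sigma\Lambda_*-t)$. By Proposition 6.1, the left side of (21) has ultralimit
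$$-\sqrt{(d^2-4)(\Lambda_*^2-\rho^2)}<0.$$
This contradicts (21). ∎

## 8. Exact relations and the proof of Theorem B

**Lemma 8.1.** Suppose Hermitian matrix tuples $X^{(k)}$ converge strongly to $z$ and $\limsup\lambda(X^{(k)})<1$. Then, for large $k$, there are Hermitian tuples satisfying (1) at operator-norm distance $o(1)$ from $X^{(k)}$.

*Proof.* Let $V$ be the space of pairs $(\alpha,\beta)$, where $\alpha\in\mathbb R^d$ and $\beta$ is a real symmetric traceless $d\times d$ matrix. Define
$$F(X)=\Big(\sum X_i^2-1,\ (\operatorname{tr}X_i)_i,\ \text{traceless part of }(\operatorname{tr}X_iX_j)_{ij}\Big).$$
We use operator norms on matrices and a fixed norm on $V$. The zeros of $F$ are exactly the solutions of (1), and $F(X^{(k)})\to0$. Write the derivative as $DF(X)Y=(\sum\{X_i,Y_i\},\ell_X(Y))$, with $\ell_X(Y)\in V$.

It suffices to show that, for $X=X^{(k)}$ with $k$ large, every equation $DF(X)Y=f$ has a solution with $\|Y\|\le C\|f\|$, where $C$ is independent of $k$. Indeed, $F$ is quadratic with dimension-free bounds. Start at $X$ and repeatedly add such a solution, with $f$ equal to minus the current value of $F$. This converges geometrically to a zero within $2C\|F(X)\|$ of $X$.

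**The first component.** By duality, bounded solvability of $\sum\{X_i,Y_i\}=f$ is equivalent to
$$\sum_i\|\{X_i,y\}\|_1\ge c\|y\|_1\qquad(y=y^*). \tag{22}$$
Normalise $\|y\|_1=1$ and put $y'=\operatorname{sgn}(y)|y|^{1/2}$. The spectral gap and the small defect give
$$\sum_i\|\{X_i,y'\}\|_2^2=2\operatorname{tr}\Big(y'^2\sum X_i^2\Big)+2\langle y',\Psi_Xy'\rangle\ge c'>0.$$

Let $U_i$ be the Cayley transform of $\begin{pmatrix}0&X_i\\X_i&0\end{pmatrix}$, and write $\hat y=y\oplus(-y)$. For $p=1,2$, the norms $\|\{X_i,y\}\|_p$ and $\|U_i\hat yU_i^*-\hat y\|_p$ are comparable, with absolute constants. The same holds for $y'$.

The Mazur map $y\mapsto y'$ commutes with unitary conjugation. It is $\frac12$-Hölder from the unit ball of $L^1$ to $L^2$, with a universal constant [Ric]. Hence the $L^2$ lower bound implies (22). Mazur maps were used in a similar way for quantum expanders in [EM].

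**The remaining components.** We claim that $\ell_z$ maps the space
$$\Big\{Y\in\mathcal S_{sa}^d:\sum\{z_i,Y_i\}=0\Big\}$$
onto $V$. Suppose $(\alpha,\beta)$ annihilates the image. The distribution of $z$ is $O(d)$-invariant, so we may assume that $\beta$ is diagonal.

Put $v_i=\alpha_i+2\beta_iz_i$ and $y=\frac12(1+\Psi)^{-1}\sum\{z_i,v_i\}$. By Lemma 5.1, $y\in\mathcal S$. The tuple $Y_i=v_i-\{z_i,y\}$ lies in the space above, so
$$0=\sum\tau(v_iY_i)=\sum\|Y_i\|_2^2.$$
Thus $\{z_i,y\}=v_i$. Applying the conditional expectation $E_i$ onto $W^*(z_i)$ gives
$$2z_i(E_iy-\beta_i)=\alpha_i.$$
By (O2), $z_i$ is not invertible, so $\alpha_i=0$. It also has no kernel, so $E_iy=\beta_i$. Hence $\beta_i=\tau(y)$ for every $i$. Since $\beta$ is traceless, $\beta=0$, which proves the claim.

Choose preimages of a basis of $V$, approximate them by self-adjoint polynomials, and evaluate these at $X$. By strong convergence we obtain uniformly bounded directions $Y$ for which $\sum\{X_i,Y_i\}$ is arbitrarily small and $\ell_X(Y)$ is arbitrarily close to the chosen basis vectors.

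Together with (22), this solves $DF(X)Y=f$ up to an error $\|f\|/2$, with $\|Y\|\le C\|f\|$. Iterating removes the error. ∎

*Proof of Theorem B.* Fix $\varepsilon>0$ and finitely many polynomials. Call $n$ *good* if some Hermitian tuple $X$ in $M_n$ satisfies (1), has $\lambda(X)\le\rho+\varepsilon$, and gives these polynomials norms and traces within $\varepsilon$ of their values at $z$.

Suppose that the set $I$ of dimensions that are not good is infinite. Choose a free ultrafilter $\omega$ containing $I$. By Proposition 7.1 there are models $x_k$ with defects tending to zero and $\limsup\Lambda(x_k)\le\rho$. By Lemma 2.1(c), they converge strongly to $z$.

By [HT] and concentration, we can choose dimensions $n_k\in I$ and realisations $X^{(k)}$ of $x_k^{(n_k)}$ that converge strongly to $z$ and satisfy $\limsup\lambda(X^{(k)})\le\rho$. Lemma 8.1 then shows that $n_k$ is good for large $k$, a contradiction.

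So all large $n$ are good. A diagonal choice over $\varepsilon$ and the polynomials, combined with Theorem A, completes the proof. ∎
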